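# A sharp convexity threshold for the fractional heat flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** If heat is initially spread uniformly over a convex body, the classical heat flow has convex superlevel sets and a single hottest point at all times. We study these properties for the flow generated by $-(-\Delta)^{\beta/2}$, whose kernel is not log-concave. For every $\beta\in[2/3,2)$ and in every dimension, the solution has exactly one critical point, which is a nondegenerate maximum, and it is strictly quasi-concave on the body. In the same range, the isotropic stable law satisfies a Brunn–Minkowski inequality on convex sets containing the origin, with no symmetry assumption. The threshold $2/3$ is sharp for both convexity statements: below it, they fail for the cube in high dimension. The proofs rest on a weighted Poincaré inequality for Gaussian scale mixtures that requires log-concavity of the scale profile on one side of its mode only. As consequences, cooling times satisfy a Brunn–Minkowski inequality, and mean shift with a stable kernel converges to the mode from every starting point.

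## 1 Introduction

Smoothing a convex body $K\subset\mathbb R^d$ by a radially decreasing kernel $k$ produces a function $k*\mathbf 1_K$ whose maximizers are called centers of $K$. They are hot spots when $k$ is a heat kernel, and population modes when $k$ is the kernel of a density estimator. Whether a convex body has only one center has been studied by Moszyńska (2000), O'Hara (2012) and Sakata (2016). We consider this problem for the fractional heat equation
$$
\partial_tu+(-\Delta)^{\beta/2}u=0,\qquad u(0,\cdot)=\mathbf 1_K,\qquad 0<\beta<2 .
$$
Let $\mu_\beta$ be the isotropic stable law with characteristic function $e^{-|\xi|^\beta}$. The solution is
$$
u_K(t,x)=\mu_\beta\big(t^{-1/\beta}(K-x)\big). \tag{1}
$$

Existing results fall into three groups.

The first exploits the concavity of the radial function of $K$ with respect to its base point (Moszyńska, 2000; O'Hara, 2012; Sakata, 2016). It gives concavity on $K$ when $r^{d-1}k(r)$ is nonincreasing, which excludes every bounded kernel if $d\ge2$.

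The second transfers convexity from the kernel to the convolution (Prékopa, 1973; Borell, 1975; Brascamp and Lieb, 1976). It requires $k^{-1/d}$ to be convex. This covers the Gaussian and Cauchy kernels, $\beta=2$ and $\beta=1$, but it fails when $\beta<2$ is close to $2$ (Proposition 3.4).

The third establishes Brunn–Minkowski inequalities under a restriction on the position of the sets. For Gaussian mixtures and rotation-invariant measures, the sets are origin-symmetric (Eskenazis, Nayar and Tkocz, 2018; Cordero-Erausquin and Rotem, 2023), so they cannot be translates of a general body. Convex sets that merely contain the origin have been treated for log-concave measures (Kolesnikov and Livshyts, 2021).

As far as we know, neither uniqueness of the hot spot nor convexity of the superlevel sets inside $K$ was previously established for general convex bodies in all dimensions at any index other than $\beta=1$ and $\beta=2$.

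We work with the mixing variable instead of the kernel. A Gaussian scale mixture is the law $\mu$ of $G/R$, where $G$ has the standard Gaussian law $\gamma$ and $R>0$ is independent of $G$. If $\log R$ has a density, then
$$
\mu(C)=\int_0^\infty\gamma(rC)\,q(r)\,\frac{dr}{r}, \tag{2}
$$
and we call $q$ the *scale profile*. When a convex set $C$ contains the origin, $r\mapsto\gamma(rC)$ is nondecreasing. This monotonicity compensates for any lack of log-concavity of $q$ to the left of its mode, which is the side that produces the heavy tails of $\mu$.

The paper makes three contributions.

1. *A criterion for Gaussian scale mixtures.* Suppose that $q$ is unimodal and log-concave to the right of its mode. Then $\mu$ is quasi-concave under Minkowski addition of convex sets containing the origin, and every convex body has a unique, nondegenerate center.

2. *The threshold for the fractional heat flow.* The stable profile satisfies the criterion for $\beta\ge2/3$. For each $\beta<2/3$, convexity fails for a cube. Hence $u_K(t,\cdot)$ is quasi-concave on $K$ for all convex bodies, times and dimensions **if and only if $\beta\ge 2/3$**.

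3. *Two applications.* We obtain a Brunn–Minkowski inequality for cooling times and global convergence of mean shift.

The question of convexity is therefore answered at every index. Uniqueness of the hot spot is proved for $\beta\ge2/3$ and is not decided here for smaller $\beta$.

**Outline.** Section 2 states the results for scale mixtures (Theorems 2.2 and 2.3). Section 3 specializes them to stable laws and establishes sharpness (Theorems 3.2 and 3.3). Section 4 contains the applications, and Section 5 lists what remains open. The proofs are collected in the Supplementary Material.

**Notation.** A convex body is a compact convex set with nonempty interior. We write $\varphi$ for the standard Gaussian density on $\mathbb R^d$ and $\Phi$ for the standard normal distribution function. A function $f$ on a convex set is quasi-concave if $f((1-\lambda)x+\lambda y)\ge\min\{f(x),f(y)\}$. It is strictly quasi-concave if the inequality is strict for $x\neq y$ and $0<\lambda<1$. Subscripts such as $\Psi_{ve}$ denote directional derivatives.

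## 2 Convexity and mode uniqueness for Gaussian scale mixtures

Throughout this section, $\mu$ is a probability measure of the form (2) whose profile satisfies the following condition.

**Assumption 1 (One-sided log-concavity).** The function $q$ is positive and $C^2$ on $(0,\infty)$, and there is $r_0>0$ such that
$$
q'\ge0\ \text{ on }(0,r_0],\qquad q'\le0\ \text{ and }\ (\log q)''\le0\ \text{ on }[r_0,\infty).
$$

Since $\int q(r)\,dr/r=1$, the profile is not constant on $[r_0,\infty)$. It therefore decays at least exponentially, and $R$ has finite moments of all positive orders. The idea that log-concavity on one side of the mode can be enough for unimodality goes back to the one-dimensional work of Yamazato (1978).

Both theorems of this section come from the next inequality, proved in Supplementary Material S1.

**Lemma 2.1 (Weighted Poincaré inequality).** *Let $I=[r_1,r_2]$ with $0<r_1<r_0<r_2$. Let $V\in C^2(I)$ satisfy $V'\le0$, and set $d\nu=e^{-V}q\,dr$. Let $g\in C^1(I)$ satisfy $\int_Ig\,d\nu=0$. If $\kappa\in C(I)$ satisfies*
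$$
2g'(r)s-V''(r)s^2\le\kappa(r)\qquad\text{for all }r\in I,\ s\in\mathbb R,
$$
*then*
$$
\int_I r\,g^2\,d\nu\le\int_I r\,\kappa\,d\nu .
$$

When $V''>0$, the best choice is $\kappa=g'^2/V''$. If $q$ is log-concave everywhere, the lemma is an infinitesimal form of the theorem of Ball (1988). It is then also a one-dimensional case of the Brascamp–Lieb inequality with a concave weight due to Cordero-Erausquin, Livshyts and Rotem (2026). The new point is that $\nu$ need not be log-concave. A Hardy-type identity absorbs the negative curvature on $[r_1,r_0]$.

**Theorem 2.2 (Brunn–Minkowski inequality).** *For all convex sets $C_0,C_1\subset\mathbb R^d$ containing the origin and all $\lambda\in[0,1]$,*
$$
\mu\big((1-\lambda)C_0+\lambda C_1\big)\ge\min\{\mu(C_0),\mu(C_1)\}. \tag{3}
$$

**Theorem 2.3 (Uniqueness of the mode).** *Let $K\subset\mathbb R^d$ be a convex body and let $p_K(x)=\mu(K-x)$.*

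*(i) If $x\in K$, $e\ne0$ and $\partial_ep_K(x)=0$, then $\partial_e^2p_K(x)<0$. In particular, $p_K$ is strictly quasi-concave on $K$.*

*(ii) The function $p_K$ has exactly one critical point in $\mathbb R^d$. This point lies in the interior of $K$, it is the global maximizer, and the Hessian there is negative definite.*

The proofs are in Supplementary Material S2.

**Remark.** The proof of Theorem 2.2 uses only that $\gamma$ has a log-concave density. Inequality (3) therefore holds for scale mixtures of any log-concave density, symmetric or not.

## 3 Stable laws: the threshold 2/3

The law $\mu_\beta$ is a Gaussian scale mixture with $R=(2S)^{-1/2}$, where $S$ is the positive stable variable with $\mathbb Ee^{-sS}=e^{-s^{\beta/2}}$. For $\beta>1$, the density of $\log S$ is not log-concave (Simon, 2011a). We use a different coordinate, determined by the exponent
$$
\theta=\frac{2\beta}{2-\beta},\qquad\text{for which}\qquad \theta\ge1\iff\beta\ge\tfrac23 .
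$$

**Proposition 3.1 (Shape of the stable profile).** *Let $0<\beta<2$. The profile of $\mu_\beta$ is $q(r)=Q(r^\theta)$, where $Q$ is smooth, positive and strictly log-concave on $(0,\infty)$ and tends to $0$ at both ends. Moreover, there is $c>0$ such that*
$$
\mathbb P(R>r)\le e^{-cr^\theta}\ \text{ for all }r\ge0,\qquad \lim_{r\to\infty}r^{-\theta}\log\mathbb P(R>r)=-c. \tag{4}
$$
*If $\beta\ge2/3$, then $q$ satisfies Assumption 1.*

Combining this proposition with Section 2 and formula (1) gives the positive half of the main result.

**Theorem 3.2 (Convex superlevel sets and a unique hot spot).** *Let $2/3\le\beta<2$ and $d\ge1$. Then $\mu_\beta$ satisfies (3) for all convex sets containing the origin. For every convex body $K\subset\mathbb R^d$ and every $t>0$, the function $u_K(t,\cdot)$ is strictly quasi-concave on $K$. It has exactly one critical point in $\mathbb R^d$, a nondegenerate global maximum in the interior of $K$.*

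When $\theta<1$, the tail (4) is heavier than exponential. In high dimension, the temperature near a corner of a cube is governed by this tail, and convexity is lost.

**Theorem 3.3 (Sharpness).** *Let $0<\beta<2/3$. There is $d_0$ such that, for every $d\ge d_0$ and all sufficiently small $t>0$, the function $u_{[0,1]^d}(t,\cdot)$ is not quasi-concave on $[0,1]^d$. In particular, (3) fails for $\mu_\beta$ and two translates of a cube that both contain the origin.*

The requirement that the sets contain the origin cannot be removed from Theorem 3.2.

**Proposition 3.4 (Role of the origin).** *There is $\beta_0<2$ such that, for $\beta_0<\beta<2$ and every $d\ge1$, inequality (3) fails for $\mu_\beta$ and two parallel slabs.*

By the characterization of Borell (1975), the density of $\mu_\beta$ raised to the power $-1/d$ is therefore not convex in this range. Proposition 3.1 is proved in Supplementary Material S3, Theorem 3.3 in S4, and Proposition 3.4 in S5.

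**Remark.** Theorems 2.2 and 2.3 also apply to the relativistic stable semigroups generated by $m-(m^{2/\beta}-\Delta)^{\beta/2}$, for $m>0$ and $\beta\ge2/3$. Their profiles are rescaled stable profiles multiplied by $c_1e^{-c_2/r^2}$. This factor is log-concave in $r^\theta$, so Assumption 1 follows as in Step 3 of S3.

## 4 Applications: cooling times and mean shift

Fix a level $\ell\in(0,1)$. For $x$ in the interior of $K$, formula (1) shows that $u_K(t,x)$ decreases continuously and strictly from $1$ to $0$. Let $T_\ell(K,x)$ be the time at which it equals $\ell$. Then $T_\ell(K)=\sup_xT_\ell(K,x)$ is the time at which the peak temperature falls to $\ell$.

**Corollary 4.1 (Cooling times).** *Let $2/3\le\beta<2$. The function $T_\ell(K,\cdot)^{1/\beta}$ is concave on the interior of $K$. For all convex bodies $K_0,K_1$ and all $\lambda\in[0,1]$,*
$$
T_\ell\big((1-\lambda)K_0+\lambda K_1\big)^{1/\beta}\ge(1-\lambda)\,T_\ell(K_0)^{1/\beta}+\lambda\,T_\ell(K_1)^{1/\beta}.
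$$

The second application concerns mode seeking. With $\omega(y)=\mathbb E[R^{d+2}\varphi(Ry)]$, the population mean-shift map for the uniform distribution on $K$ is
$$
M(x)=\frac{\int_Ky\,\omega(y-x)\,dy}{\int_K\omega(y-x)\,dy}.
$$

**Corollary 4.2 (Global convergence of mean shift).** *Under Assumption 1, and in particular for stable kernels with $\beta\ge2/3$, the iterates $x_{n+1}=M(x_n)$ converge to the unique maximizer of $p_K$ from every $x_0\in\mathbb R^d$.*

Both corollaries are proved in Supplementary Material S6.

## 5 Conclusion

The fractional heat flow keeps the superlevel sets inside every convex body convex, in every dimension, exactly when $\beta\ge2/3$. In that range the hot spot is unique and nondegenerate. The threshold is the index at which the inverse scale $R$ has an exponential tail. The heavy tails of the stable law come from the other end of the profile, and they cause no obstruction inside the body.

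The results have limits. The counterexample of Theorem 3.3 destroys convexity but does not produce a second hot spot, and it needs a large dimension. The method also does not reach the Riesz kernels $|x|^{\alpha-d}$ with $1<\alpha<d+1$, the range left open by O'Hara (2012).

Three questions follow. Is the hot spot still unique for $\beta<2/3$? What is the convexity threshold in a fixed dimension? Does uniqueness persist for general log-concave initial data?

## References

- Ball, K. (1988). Logarithmically concave functions and sections of convex sets in $\mathbb R^n$. *Studia Math.* 88, 69–84.
- Borell, C. (1975). Convex set functions in $d$-space. *Period. Math. Hungar.* 6, 111–136.
- Brascamp, H. J. and Lieb, E. H. (1976). On extensions of the Brunn–Minkowski and Prékopa–Leindler theorems. *J. Funct. Anal.* 22, 366–389.
- Comaniciu, D. and Meer, P. (2002). Mean shift: a robust approach toward feature space analysis. *IEEE Trans. Pattern Anal. Mach. Intell.* 24, 603–619.
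- Cordero-Erausquin, D., Livshyts, G. V. and Rotem, L. (2026). Remarks on the Brascamp–Lieb inequality. arXiv:2610.34289.
- Cordero-Erausquin, D. and Rotem, L. (2023). Improved log-concavity for rotationally invariant measures of symmetric convex sets. *Ann. Probab.* 51, 987–1003.
- Eskenazis, A., Nayar, P. and Tkocz, T. (2018). Gaussian mixtures: entropy and geometric inequalities. *Ann. Probab.* 46, 2908–2945.
- Kanter, M. (1975). Stable densities under change of scale and total variation inequalities. *Ann. Probab.* 3, 697–707.
- Kolesnikov, A. V. and Livshyts, G. V. (2021). On the Gardner–Zvavitch conjecture: symmetry in inequalities of Brunn–Minkowski type. *Adv. Math.* 384, 107689.
- Moszyńska, M. (2000). Looking for selectors of star bodies. *Geom. Dedicata* 81, 131–147.
- O'Hara, J. (2012). Renormalization of potentials and generalized centers. *Adv. Appl. Math.* 48, 365–392. arXiv:1008.2731.
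- Prékopa, A. (1973). On logarithmic concave measures and functions. *Acta Sci. Math. (Szeged)* 34, 335–343.
- Sakata, S. (2016). Experimental investigation on the uniqueness of a center of a body. arXiv:1603.02926.
- Simon, T. (2011a). Multiplicative strong unimodality for positive stable laws. *Proc. Amer. Math. Soc.* 139, 2587–2595.
- Simon, T. (2011b). A multiplicative short proof for the unimodality of stable densities. *Electron. Commun. Probab.* 16, 623–629.
- Yamazato, M. (1978). Unimodality of infinitely divisible distribution functions of class $L$. *Ann. Probab.* 6, 523–531.

# Supplementary material

The proofs use two published results.

- **Prékopa's theorem** (Prékopa, 1973). Marginals of log-concave functions are log-concave. In particular, convolution preserves log-concavity, and $\gamma((1-\lambda)C_0+\lambda C_1)\ge\gamma(C_0)^{1-\lambda}\gamma(C_1)^\lambda$ for convex sets $C_0,C_1$.

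- **Kanter's formula** (Kanter, 1975). Let $0<a<1$ and let $S>0$ satisfy $\mathbb Ee^{-sS}=e^{-s^a}$. Then, for $y\ge0$,
$$
\mathbb P\big(S^{-a/(1-a)}>y\big)=\frac1\pi\int_0^\pi e^{-yA_a(s)}\,ds,\qquad
A_a(s)=\left[\frac{\sin^a(as)\,\sin^{1-a}((1-a)s)}{\sin s}\right]^{1/(1-a)}.
$$

## S1 Proof of Lemma 2.1

Set $W=-\log q$, $U=V+W$ and $\varrho=e^{-U}$. Unmarked integrals are over $I$ with respect to $dr$. Define
$$
w(r)=\frac1{\varrho(r)}\int_r^{r_2}g\varrho .
$$
Then $(w\varrho)'=-g\varrho$, that is, $g=U'w-w'$, and hence $w\in C^2(I)$. Since $\int g\varrho=0$, the function $w$ vanishes at both endpoints.

**Step 1: An exact identity.** This step is the usual $L^2$ argument for Brascamp–Lieb inequalities, with the weight $r$. Integration by parts gives
$$
\int rg^2\varrho=-\int rg\,(w\varrho)'=\int rg'w\varrho+\int gw\varrho,
\qquad
\int gw\varrho=-\int w\,(w\varrho)'=\int ww'\varrho .
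$$
Differentiating $g=U'w-w'$ yields $g'=U''w-(w'\varrho)'/\varrho$. Therefore
$$
\int rg'w\varrho=\int r\big(U''w^2+w'^2\big)\varrho+\int ww'\varrho .
$$
Eliminating $\int ww'\varrho$ between these relations, we obtain
$$
\int rg^2\varrho=\int r\big(2g'w-V''w^2\big)\varrho-\int r\big(w'^2+W''w^2\big)\varrho . \tag{S1}
$$
The first integral on the right is at most $\int r\kappa\varrho$. It remains to show that the second is nonnegative.

**Step 2: The two sides of the mode.** On $[r_0,r_2]$ we have $W''\ge0$, so the integrand is nonnegative. On $[r_1,r_0]$, use
$$
\big(rW'w^2\varrho\big)'=\Big[W'w^2+rW''w^2+2rW'ww'-rW'(V'+W')w^2\Big]\varrho .
$$
This derivative integrates to zero over $[r_1,r_0]$, because $w(r_1)=0$ and $W'(r_0)=0$. Subtracting it from the integrand gives
$$
\int_{r_1}^{r_0}r\big(w'^2+W''w^2\big)\varrho
=\int_{r_1}^{r_0}\Big[r\,(w'-W'w)^2+(-W')(1-rV')\,w^2\Big]\varrho .
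$$
On this interval $W'\le0$ and $V'\le0$, so the right side is nonnegative. Together with (S1), this proves the lemma. ∎

## S2 Proofs of Theorems 2.2 and 2.3

### S2.1 A second-order criterion

**Proposition S1.** *Let $v,e$ be vectors, and let $\Omega$ be an open convex set containing $r(v+\lambda e)$ for all $r>0$ and $\lambda\in\mathbb R$. Let $H=e^{-\Psi}:\Omega\to(0,1]$ be $C^2$ and log-concave, with $H_e$ and $H_{ee}$ bounded. Assume that $r\mapsto H(rv)$ is nondecreasing, and that the matrix*
$$
\mathcal A(r)=\begin{pmatrix}\Psi_{vv}&\Psi_{ve}\\ \Psi_{ve}&\Psi_{ee}\end{pmatrix}(rv)
$$
*is positive definite for at least one $r>0$. Set*
$$
P(\lambda)=\int_0^\infty H\big(r(v+\lambda e)\big)\,q(r)\,\frac{dr}r .
$$
*If $P'(0)=0$, then $P''(0)<0$.*

*Proof.* Let $V(r)=\Psi(rv)$, $g(r)=\Psi_e(rv)$ and $d\nu=e^{-V}q\,dr$. Then $V'\le0$, $V''=\Psi_{vv}$ and $g'=\Psi_{ve}$.

Since $H_e$ and $H_{ee}$ are bounded and $\mathbb ER^2<\infty$, we may differentiate under the integral sign:
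$$
P'(0)=-\int_0^\infty g\,d\nu,\qquad P''(0)=\int_0^\infty r\,\big(g^2-\Psi_{ee}(rv)\big)\,d\nu .
$$
For the same reason, the functions $1$, $r$, $g$, $rg$ and $r(g^2-\Psi_{ee})$ are $\nu$-integrable.

The matrix $\mathcal A$ is continuous and positive semidefinite, and it is positive definite on some interval. Hence there is a continuous, compactly supported function $\delta\ge0$, not identically zero, such that $\mathcal A-\operatorname{diag}(0,\delta)$ is positive semidefinite. Evaluating this quadratic form at $(s,-1)$ gives
$$
2g's-V''s^2\le\Psi_{ee}-\delta\qquad\text{for all }s\in\mathbb R.
$$

Let $I_n=[1/n,n]$ with $n$ large, and let $\bar g_n$ be the $\nu$-average of $g$ on $I_n$. Lemma 2.1, applied to $g-\bar g_n$, gives
$$
\int_{I_n}r\big((g-\bar g_n)^2-\Psi_{ee}\big)\,d\nu\le-\int_{I_n}r\delta\,d\nu .
$$
The hypothesis $P'(0)=0$ implies $\bar g_n\to0$. Letting $n\to\infty$, we get $P''(0)\le-\int r\delta\,d\nu<0$. ∎

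We will also use an elementary fact. Suppose that a $C^2$ function on an interval has a negative second derivative at every zero of its first derivative. Then the first derivative has at most one zero, where it passes from positive to negative. Such a function is strictly quasi-concave.

### S2.2 Proof of Theorem 2.3

**Step 1: Points of $K$.** For $r>0$ and $z\in\mathbb R^d$, let
$$
H(r,z)=\gamma(rK-z)=\int\mathbf 1_{\{y\in rK\}}\,\varphi(y-z)\,dy=r^d\int_K\varphi(ry-z)\,dy .
$$
The set $\{(r,y):r>0,\ y\in rK\}$ is convex, so $H$ is log-concave by Prékopa's theorem. It is smooth and positive. Its derivatives in $z$ are bounded, since $H(r,\cdot)$ is the Gaussian convolution of a function bounded by $1$. By (2),
$$
p_K(x)=\int_0^\infty H(r,rx)\,q(r)\,\frac{dr}r .
$$

Fix $x\in K$ and $e\ne0$, and consider the vectors $v=(1,x)$ and $(0,e)$. The function $H(rv)=\gamma(r(K-x))$ is nondecreasing in $r$, because $K-x$ is convex and contains the origin.

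Next write $\Psi=-d\log r+\Psi_0$, where $\Psi_0(r,z)=-\log\int_K\varphi(ry-z)\,dy$. The function $\Psi_0$ is smooth on $\mathbb R\times\mathbb R^d$, and $\Psi_0(0,z)=|z|^2/2+\text{const}$. As $r\to0$ along the ray, it follows that
$$
\Psi_{vv}=d/r^2+O(1),\qquad \Psi_{ve}=O(1),\qquad \Psi_{ee}\to|e|^2 .
$$
Thus $\mathcal A(r)$ is positive definite for small $r$. Proposition S1 gives the first assertion of (i). Applying the elementary fact to segments in $K$ gives the second.

**Step 2: Critical points.** If $x$ is not an interior point of $K$, there is $e\neq0$ with $e\cdot(y-x)\ge0$ for all $y\in K$. Then
$$
\partial_ep_K(x)=\int_Ke\cdot(y-x)\,\omega(y-x)\,dy>0,
$$
where $\omega(y)=\mathbb E[R^{d+2}\varphi(Ry)]$. All critical points are therefore interior to $K$, and their Hessians are negative definite by (i).

A global maximizer exists, because $p_K$ is continuous, positive and tends to $0$ at infinity. Two distinct critical points would give two zeros of the derivative along a segment in $K$, contradicting the elementary fact. This proves (ii). ∎

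### S2.3 Proof of Theorem 2.2

We may assume that $0<\lambda<1$ and that both sets have positive measure. Define
$$
H_0(s_0,s_1)=\gamma(s_0C_0+s_1C_1)\quad\text{for }s_0,s_1\ge0,
$$
and set $H_0=0$ elsewhere on $\mathbb R^2$. Since the sets are convex, Prékopa's theorem shows that $H_0$ is log-concave. It is positive, and hence continuous, in the open quadrant. Since both sets contain the origin, $H_0$ is nondecreasing in each coordinate on $\mathbb R^2$.

Let $\phi_n$ be the centered Gaussian density on $\mathbb R^2$ with covariance $n^{-1}\mathrm{Id}$, and set
$$
H_n(s_0,s_1)=(H_0*\phi_n)(s_0,s_1)\,\Phi(s_0+n)\,\Phi(s_1+n).
$$
This function is smooth, takes values in $(0,1]$, has bounded first and second derivatives, and is nondecreasing in each coordinate. The Hessian of $-\log H_n$ is positive definite everywhere, because $H_0*\phi_n$ is log-concave and $(\log\Phi)''<0$.

Proposition S1 thus applies with $v=(1-\lambda,\lambda)$ and $e=(-1,1)$, for every $\lambda\in(0,1)$. By the elementary fact,
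$$
\lambda\mapsto\int_0^\infty H_n\big(r(1-\lambda),r\lambda\big)\,q(r)\,\frac{dr}r
$$
is quasi-concave on $(0,1)$. In the open quadrant, $H_n\to H_0$ pointwise. By dominated convergence, $P(\lambda)=\mu((1-\lambda)C_0+\lambda C_1)$ is quasi-concave on $(0,1)$.

For $0<\lambda_0<\lambda<\lambda_1<1$, we deduce
$$
P(\lambda)\ge\min\{P(\lambda_0),P(\lambda_1)\}\ge\min\big\{\mu((1-\lambda_0)C_0),\ \mu(\lambda_1C_1)\big\}.
$$
Since $\mu$ has a density, letting $\lambda_0\to0$ and $\lambda_1\to1$ gives (3). ∎

## S3 Proof of Proposition 3.1

**Step 1: Kanter's function.** Let $a=\beta/2$, so that $\theta/2=a/(1-a)$, and put $A=2^{\theta/2}A_a$. Kanter's formula gives
$$
\mathbb P(R>r)=\frac1\pi\int_0^\pi e^{-r^\theta A(s)}\,ds. \tag{S2}
$$

The monotonicity and convexity properties of $A$ are known (Kanter, 1975; Simon, 2011b), and we include a short verification. The expansion $\log(\sin s/s)=-\sum_{k\ge1}\zeta(2k)s^{2k}/(k\pi^{2k})$ yields
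$$
(1-a)\log A(s)=\text{const}+\sum_{k\ge1}\frac{\zeta(2k)}{k\pi^{2k}}\Big(1-a^{2k+1}-(1-a)^{2k+1}\Big)s^{2k}.
$$
All coefficients are positive. Hence $\log A$ is strictly increasing and strictly convex on $(0,\pi)$. Moreover, $A(s)=c+O(s^2)$ at $0$ for some $c>0$, and $A(s)\to\infty$ at $\pi$. Both statements in (4) now follow from (S2).

The function $D=1/(\log A)'$ is positive and strictly decreasing. It is $O(1/s)$ at $0$ and tends to $0$ at $\pi$.

**Step 2: Log-concavity of $Q$.** Differentiating (S2) gives $q(r)=Q(r^\theta)$, where
$$
Q(y)=\frac\theta\pi\int_0^\pi yA(s)\,e^{-yA(s)}\,ds .
$$
This function is smooth and positive. It tends to $0$ at both ends by dominated convergence. Since $DA'=A$,
$$
yAe^{-yA}=e^{-cy}\,D\,\frac{\partial}{\partial s}\Big(1-e^{-y(A-c)}\Big).
$$
Integrate by parts in $s$. The boundary terms vanish by Step 1, and we obtain
$$
Q(y)=\frac\theta\pi\,e^{-cy}\int_0^\pi\Big(1-e^{-y(A(s)-c)}\Big)\,|D'(s)|\,ds .
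$$
The integral is a positive, strictly concave function of $y$. Hence $Q$ is strictly log-concave, and it has a unique maximizer $y_0>0$.

**Step 3: Assumption 1.** Set $r_0=y_0^{1/\theta}$. Then $q$ increases up to $r_0$ and decreases afterwards. If $r\ge r_0$ and $\theta\ge1$, then
$$
(\log q)''(r)=\theta^2r^{2\theta-2}(\log Q)''(r^\theta)+\theta(\theta-1)r^{\theta-2}(\log Q)'(r^\theta)\le0,
$$
because both terms are nonpositive. ∎

## S4 Proof of Theorem 3.3

Here $\theta<1$. We first express the measure of a translated orthant through a variational limit. We then show that this limit is not quasi-concave, and finally return to the cube.

Let $L=\log(2\Phi)$. It is increasing, with $L(0)=0$ and $L\le\log2$. It satisfies
$$
L''(y)=-L'(y)\big(y+L'(y)\big)\in(-1,0),
$$
where the lower bound holds because $1+L''(y)$ is the variance of a standard normal variable conditioned to be at most $y$.

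For an integer $n\ge1$, for $z\ge0$ and for $\xi\in\mathbb R^2$, define
$$
J_\xi(z)=nL(z\xi_1)+L(z\xi_2),\qquad \Gamma(z,\xi)=J_\xi(z)-z^\theta,\qquad F(\xi)=\max_{z\ge0}\Gamma(z,\xi).
$$
Since $\Gamma(0,\xi)=0$ and $J_\xi\le(n+1)\log2$, we have $F\ge0$. The maximum is attained in a compact interval that does not depend on $\xi$.

**Step 1: The variational limit.** For $N\ge1$, let $d=(n+1)N$ and $\tau_N=(N/c)^{1/\theta}$, with $c$ as in (4). For $\xi\in[0,\infty)^2$, let $x(\xi)\in\mathbb R^d$ have its first $nN$ coordinates equal to $\xi_1/\tau_N$ and its last $N$ coordinates equal to $\xi_2/\tau_N$. Write $O=[0,\infty)^d$. Conditioning on $R$ gives
$$
2^d\mu_\beta\big(O-x(\xi)\big)=\mathbb E\exp\big(NJ_\xi(R/\tau_N)\big).
$$
We claim that
$$
\lim_{N\to\infty}\frac1N\log\mathbb E\exp\big(NJ_\xi(R/\tau_N)\big)=F(\xi). \tag{S3}
$$

The function $J_\xi$ is nondecreasing, so the expectation is at least $e^{NJ_\xi(z)}\,\mathbb P(R>\tau_Nz)$ for every $z\ge0$. By (4), this gives the lower bound in (S3).

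For the upper bound, fix $\eta>0$ and an integer $j$ with $(j\eta)^\theta\ge(n+1)\log2$. Let $\Lambda$ be a Lipschitz constant of $J_\xi$ on $[0,\infty)$. By (4), the expectation is at most
$$
\sum_{i=0}^{j-1}e^{NJ_\xi((i+1)\eta)-N(i\eta)^\theta}+e^{N(n+1)\log2-N(j\eta)^\theta}\le(j+1)\,e^{N(F(\xi)+\Lambda\eta)} .
$$
Letting $N\to\infty$ and then $\eta\to0$ proves (S3).

**Step 2: A nondegenerate maximizer.** Choose $b>0$ with $b^{-\theta}<L(1)$. The function $\Gamma(z,(0,b))=L(zb)-z^\theta$ does not depend on $n$. It is positive at $z=1/b$. With $y=zb$, its derivative in $z$ is
$$
z^{\theta-1}\big(b^\theta y^{1-\theta}L'(y)-\theta\big).
$$

The function $y^{1-\theta}L'(y)$ tends to $0$ at $0$ and at infinity. Its logarithm has a negative second derivative, since $\theta<1$ and $(\log L')''=-1-L''<0$. It exceeds $\theta b^{-\theta}$ somewhere, because $\Gamma(\cdot,(0,b))$ starts at $0$ and takes a positive value. It therefore crosses this level exactly twice, both times transversally.

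Consequently, $\Gamma(\cdot,(0,b))$ has a unique global maximizer $z_*>0$, at the second crossing, and $\Gamma_{zz}<0$ there. By compactness and the implicit function theorem, $F$ is smooth near $(0,b)$. At the maximizer, for every direction $e$,
$$
F_e=\Gamma_e,\qquad F_{ee}=\Gamma_{ee}-\Gamma_{ze}^2/\Gamma_{zz}.
$$

**Step 3: Failure of quasi-concavity.** Put
$$
y=z_*b,\qquad h=-L''(y)>0,\qquad \varepsilon=\theta(1-\theta)z_*^{\theta-2}>0 .
$$
None of these depends on $n$. At $(0,b)$ we have $\nabla F=z_*\big(nL'(0),L'(y)\big)$. The vector
$$
e=\left(-\frac{L'(y)}{nL'(0)},\,1\right)
$$
is orthogonal to this gradient. Using $L''(0)=-L'(0)^2$, we compute
$$
\Gamma_{ee}=-z_*^2\left(\frac{L'(y)^2}n+h\right),\qquad \Gamma_{ze}=-yh,\qquad \Gamma_{zz}=-(b^2h-\varepsilon)<0 .
$$
It follows that
$$
F_{ee}(0,b)=z_*^2\left(\frac{h\varepsilon}{b^2h-\varepsilon}-\frac{L'(y)^2}{n}\right).
$$
Fix $n$ so large that this is positive.

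By continuity, at a nearby point of the open quadrant there is a direction along which $F$ has zero first derivative and positive second derivative. The restriction of $F$ to that line has a strict local minimum. Thus there are $\xi^0,\xi^1\in(0,\infty)^2$ with
$$
F\big(\tfrac12(\xi^0+\xi^1)\big)<\min\{F(\xi^0),F(\xi^1)\}.
$$

**Step 4: The cube.** The map $\xi\mapsto x(\xi)$ is linear. By (S3), for some large $N$ there are $x^0,x^1\in O\subset\mathbb R^{d_0}$, with $d_0=(n+1)N$, such that
$$
\mu_\beta\big(O-\tfrac12(x^0+x^1)\big)<\min\{\mu_\beta(O-x^0),\ \mu_\beta(O-x^1)\}.
$$

Let $d\ge d_0$. For $x\in O$ and large $s$, let $\hat x\in[0,s]^d$ be obtained by appending $d-d_0$ coordinates equal to $s/2$. As $s\to\infty$, the sets $[0,s]^d-\hat x$ increase to $(O-x)\times\mathbb R^{d-d_0}$. The coordinate marginals of $\mu_\beta$ are again isotropic stable laws, so $\mu_\beta([0,s]^d-\hat x)\to\mu_\beta(O-x)$.

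The strict inequality therefore holds for the cube $[0,s]^d$ once $s$ is large enough. Finally, by (1),
$$
\mu_\beta\big([0,s]^d-\hat x\big)=u_{[0,1]^d}\big(s^{-\beta},\hat x/s\big),
$$
which proves the theorem. ∎

## S5 Proof of Proposition 3.4

Passing to a marginal, it suffices to treat intervals in dimension one. Let $\epsilon=2-\beta\in(0,1)$, and let $k_\beta(x)=\pi^{-1}\int_0^\infty\cos(xs)\,e^{-s^\beta}ds$ be the density of $\mu_\beta$. Taylor's formula in $\beta$ gives, uniformly in $x$,
$$
k_\beta(x)=k_2(x)+\epsilon\,j(x)+O(\epsilon^2),
$$
where $k_2(x)=(4\pi)^{-1/2}e^{-x^2/4}$ and
$$
j(x)=\frac1\pi\int_0^\infty\cos(xs)f(s)\,ds,\qquad f(s)=s^2(\log s)\,e^{-s^2}.
$$

We have $f(0)=f'(0)=0$ and $f''=2(\log s)e^{-s^2}+f_1$, where $f_1$ is bounded and both $f_1$ and $f_1'$ are integrable. Integrating by parts three times and using the Riemann–Lebesgue lemma, we find, as $x\to\infty$,
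$$
j(x)=\frac{1}{\pi x^3}\left(2\int_0^\infty\frac{\sin(xs)}s\,e^{-s^2}ds+o(1)\right)=\frac{1+o(1)}{x^3}.
$$

For small $\epsilon$, let $x_\epsilon$ be the largest solution of $k_2(x)=\epsilon x^{-3}$, and set $\eta=\epsilon x_\epsilon^{-3}$. Then $x_\epsilon\sim2\sqrt{\log(1/\epsilon)}$ and $\epsilon^2=o(\eta)$. As $\epsilon\to0$,
$$
\frac{k_\beta(x_\epsilon-1)}\eta\to\infty,\qquad \frac{k_\beta(x_\epsilon+1)}\eta\to1,\qquad\frac{k_\beta(x_\epsilon+3)}\eta\to1 .
$$
Hence
$$
\rho:=\frac{k_\beta(x_\epsilon+1)}2\left(\frac1{k_\beta(x_\epsilon-1)}+\frac1{k_\beta(x_\epsilon+3)}\right)\to\frac12 .
$$

Fix $\epsilon$ small enough that $\rho<1$. For each $x\in\{x_\epsilon-1,x_\epsilon+3\}$, take the interval of length $\delta/k_\beta(x)$ centered at $x$. As $\delta\to0$, both intervals have measure $\delta(1+o(1))$, while their Minkowski average has measure $\rho\delta(1+o(1))$. This contradicts (3) for small $\delta$. ∎

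## S6 Proofs for Section 4

**Proof of Corollary 4.1.** For $i=0,1$, let $x_i$ be an interior point of $K_i$. Set $s_i=T_\ell(K_i,x_i)^{1/\beta}$ and $C_i=(K_i-x_i)/s_i$. Each $C_i$ contains the origin, and $\mu_\beta(C_i)=\ell$.

Let $K_\lambda$, $x_\lambda$ and $s_\lambda$ be the convex combinations with weights $1-\lambda$ and $\lambda$. Then
$$
\frac{K_\lambda-x_\lambda}{s_\lambda}=\frac{(1-\lambda)s_0}{s_\lambda}\,C_0+\frac{\lambda s_1}{s_\lambda}\,C_1 .
$$
By Theorem 3.2, this set has measure at least $\ell$. Hence $T_\ell(K_\lambda,x_\lambda)^{1/\beta}\ge s_\lambda$. Taking $K_0=K_1$ gives the first claim. Taking the supremum over $x_0$ and $x_1$ gives the second. ∎

**Proof of Corollary 4.2.** Let $m(x)=\int_K\omega(y-x)\,dy$, a continuous positive function. Then $\nabla p_K(x)=m(x)(M(x)-x)$, so the fixed points of $M$ are the critical points of $p_K$.

We use the ascent argument of Comaniciu and Meer (2002). Convexity of the exponential gives
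$$
\varphi(Rz')\ge\varphi(Rz)\Big(1+\tfrac12R^2\big(|z|^2-|z'|^2\big)\Big).
$$
Take $z=y-x$ and $z'=y-M(x)$, multiply by $R^d$, and integrate over $y\in K$ and over the law of $R$. This yields
$$
p_K(M(x))-p_K(x)\ge\tfrac12\,m(x)\,|M(x)-x|^2 .
$$

For $n\ge1$ the iterates lie in the compact set $K$, on which $m$ is bounded below. Since $p_K\le1$, it follows that $|x_{n+1}-x_n|\to0$. By continuity of $M$, every limit point of the sequence is a fixed point. Theorem 2.3 shows that there is only one, so the sequence converges to it. ∎
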